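\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\ii}{\mathrm i}
\newcommand{\W}{\mathcal W}
\newcommand{\Q}{\mathcal Q}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\title[CMC deformations of Lawson surfaces]{Complete families of CMC deformations of the Lawson surfaces in every genus}
\author{Claude}
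\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $g\geq2$ we prove that the Lawson surface $\xi_{1,g}$ lies on a complete real analytic family of closed embedded constant mean curvature (CMC) surfaces in the $3$-sphere, parametrized by conformal type. This was previously known only for sufficiently large $g$. Along the family the Willmore energy increases strictly from $\Area(\xi_{1,g})$ to $8\pi$, and the surfaces converge to a doubly covered great sphere. The family contains every embedded CMC surface of genus $g$ which has the reflection symmetries of $\xi_{1,g}$ and energy at most $8\pi$. We also prove the conjecture that the area of $\xi_{k,l}$ increases in both indices.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Closed embedded CMC surfaces in the round $3$-sphere are classified in genus $0$ and $1$, but little is known about their moduli space in higher genus. The basic examples are the minimal surfaces $\xi_{k,l}$ of genus $kl$ constructed by Lawson \cite{L}. By Kusner--Mazzeo--Pollack \cite{KMP} and Kapouleas--Wiygul \cite{KW1}, the CMC surfaces near $\xi_{1,g}$ form a single curve modulo isometries. It is natural to ask where this curve goes.

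Heller and Schmitt \cite{HS} followed it numerically in low genus, see also \cite{BHS}. For $g\geq2$ they observed no bifurcation, and the surfaces collapsed to a doubly covered great sphere. Building on \cite{HHT}, Charlton, Heller, Heller and Traizet \cite[Theorems 1 and 2]{CHHT} proved this picture for all sufficiently large $g$. They solve a monodromy problem for DPW potentials by the implicit function theorem at $g=\infty$. Their explicit range $g\geq3$ concerns only the minimal member of the family. Very recently, L.~Heller and S.~Heller \cite{HH} showed that for large $g$ these surfaces minimize the Willmore energy
\[
\W(f)=\int(1+H^2)\,dA
\]
in their conformal classes.

In this paper we remove the assumption that the genus is large.

\begin{theorem}[Existence]\label{T1}
For every $g\geq2$ there is a real analytic family of conformal CMC embeddings $f_{g,\varphi}\colon M_{g,\varphi}\to\Sp^3$, $\varphi\in(0,\frac\pi2)$, of the genus $g$ Riemann surfaces
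\[
M_{g,\varphi}\colon\quad y^{g+1}=\frac{z^2-e^{2\ii\varphi}}{z^2-e^{-2\ii\varphi}}
\]
with the following properties:
\begin{itemize}
\item $f_{g,\pi/4}$ parametrizes $\xi_{1,g}$, and $f_{g,\pi/2-\varphi}$ is congruent to $f_{g,\varphi}$;
\item the mean curvature of $f_{g,\varphi}$ vanishes only for $\varphi=\frac\pi4$;
\item $\W(f_{g,\varphi})$ decreases strictly from $8\pi$ to $\Area(\xi_{1,g})$ as $\varphi$ runs from $0$ to $\frac\pi4$;
\item as $\varphi\to0$ or $\varphi\to\frac\pi2$, the mean curvature tends to $0$ and the surfaces converge to a great sphere with multiplicity two, smoothly away from $g+1$ equally spaced points on a great circle.
\end{itemize}
\end{theorem}

Here analyticity means that nearby members are normal graphs over each other which depend analytically on $\varphi$.

\begin{remark}
The range $g\geq2$ is optimal. The CMC tori near the Clifford torus are homogeneous, so an analytic family through it stays homogeneous and never approaches a sphere. In genus one the doubly covered sphere is reached only after a bifurcation to the $2$-lobed Delaunay tori, see \cite{HS}.
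\end{remark}

The surface $\xi_{1,g}$ is invariant under a group $G\cong D_{g+1}\times\Z_2\times\Z_2$ of order $8(g+1)$ generated by reflections in great spheres. So are all the $f_{g,\varphi}$, and this characterizes them.

\begin{theorem}[Uniqueness]\label{T2}
Let $g\geq2$. Every closed connected embedded CMC surface of genus $g$ in $\Sp^3$ which is invariant under $G$ and satisfies $\W\leq8\pi$ is congruent to $f_{g,\varphi}$ for exactly one $\varphi\in(0,\frac\pi4]$.
\end{theorem}

In particular, for large $g$ our family is the one of \cite{CHHT}. For minimal surfaces, Kapouleas and Wiygul \cite{KW2} characterized $\xi_{k,l}$ by its genus and its full symmetry group, and we use their theorem. Kusner, L\"u and Wang \cite{KLW} treat certain subgroups of index two. The experiments in \cite{HS} show a second symmetric family of genus $2$, so some bound on the energy is presumably necessary in Theorem \ref{T2}.

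By Kuwert--Sch\"atzle \cite{KS}, the bound $\W(f_{g,\varphi})<8\pi$ extends a corollary of \cite{CHHT} to every genus.

\begin{corollary}
For all $g\geq2$ and all $\varphi$, the infimum of $\W$ over the conformal immersions of $M_{g,\varphi}$ into $\Sp^3$ is attained by a smooth embedding.
\end{corollary}

We do not prove that $f_{g,\varphi}$ is this minimizer when $g$ is small.

In \cite{CHHT} it is also shown, with computer assistance, that $\Area(\xi_{1,g})$ increases with $g$, and monotonicity in both indices is conjectured. This has a short proof.

\begin{theorem}[Area]\label{T3}
For $k,l\geq1$, the area of $\xi_{k,l}$ is strictly increasing in $k$ and in $l$.
\end{theorem}

We prove Theorems \ref{T1} and \ref{T2} by a continuity method, without loop groups. A fundamental piece of the surface is described by a solution $u$ of the sinh-Gordon equation on a rectangle. We call the surface admissible if $u$ is monotone in both variables and the sides are not too long. The main step is that an admissible surface has no symmetric infinitesimal deformation fixing its conformal type. A step of the Pinkall--Sterling recursion \cite{PS} turns such a deformation into a solution of an overdetermined first order system, which is excluded by integrating along two sides. The step fails for $g=1$, as it must.

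We also use Lawson's correspondence \cite{L} and the balancing formula \cite{KKS}. The spherical trigonometry of CMC quadrilaterals was exploited earlier by Gro\ss e-Brauckmann and Kusner \cite{GK}.

Section \ref{S2} fixes the notation. In Section \ref{S3} we show that $\W\leq8\pi$ implies admissibility. Section \ref{S4} continues an admissible surface to all conformal types, and Section \ref{S5} determines the limit. The zeros of the mean curvature are found in Section \ref{S6}, which completes the proofs of Theorems \ref{T1} and \ref{T2}. Theorem \ref{T3} is proved in Section \ref{S7}. The appendix contains a topological lemma.

\section{Preliminaries}\label{S2}

\subsection{The Riemann surface}
Throughout, $n=g+1\geq3$ and $\alpha=\pi/n\leq\pi/3$. Fix unit vectors $m_1,\dots,m_4\in\R^4$ with $\ip{m_1}{m_2}=-\cos\alpha$ and all other pairs orthogonal. The group $G$ is generated by the reflections $r_j$ in the mirrors $\Pi_j=m_j^\perp\cap\Sp^3$. Let $\sigma$ be the isometry exchanging $m_1\leftrightarrow m_2$ and $m_3\leftrightarrow m_4$. In a suitable position, $\xi_{1,g}$ has full symmetry group $\langle G,\sigma\rangle$, of order $16n$ \cite{KW1,KW2}.

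Consider the rectangle $R=[0,a]\times[0,b]$ with coordinate $w=x+\ii y$, corners $O=0$ and $P=a+\ii b$, and sides
\[
S_1=\{y=0\},\quad S_2=\{x=0\},\quad S_3=\{y=b\},\quad S_4=\{x=a\}.
\]
Take copies $\gamma R$, $\gamma\in G$, and glue $\gamma R$ to $\gamma r_jR$ along $S_j$. With the coordinate $\zeta=w^{2/n}$ at $O$, this gives a compact Riemann surface $M$ of genus $g$ with a $G$-action. It depends only on
\[
t=\log(a/b).
\]
The quotient $M/\langle r_1r_2\rangle$ is a sphere, in which $R$ is the quarter disk with $O,a,P,\ii b$ at $e^{\ii\varphi},\ii,0,1$. This identifies $M$ with $M_{g,\varphi}$. The map $\varphi\mapsto t$ is a decreasing analytic diffeomorphism $(0,\frac\pi2)\to\R$, and $\frac\pi2-\varphi$ corresponds to $-t$.

Call a quadratic differential invariant if its real part is a $G$-invariant tensor. The form $dw^2$ extends to an invariant holomorphic quadratic differential $q$ on $M$. It vanishes only on the orbit of $O$, to order $n-2$. Any other one vanishes there at least to this order, by rotational invariance. Hence \emph{every invariant holomorphic quadratic differential is a real multiple of $q$.}

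\subsection{Symmetric CMC surfaces}
A \emph{symmetric surface} is a $G$-equivariant CMC immersion $f\colon M\to\Sp^3$. We choose $t$ and the parametrization so that $f$ is conformal. The outer conormal of $f(R)$ along $S_j$ is $\pm m_j$, with equal signs for $j=1,2$. Composing with an isometry commuting with $G$, we assume that it is $m_j$.

The unit normal $N$ is equivariant, so the Hopf differential is a real multiple of $q$. It is nonzero as $g>0$. After choosing the sign of $N$ and the size of $R$, we can write $H=\cot\theta$ with $\theta\in(0,\pi)$, such that the induced metric and the principal curvatures in the directions $\partial_x,\partial_y$ are
\[
\sin^2\theta\;e^{2u}|dw|^2,\qquad k_{1,2}=\frac{\cos\theta\pm e^{-2u}}{\sin\theta}.
\]
The Gauss equation and its linearization are
\begin{equation}\label{gauss}
\Delta u+e^{2u}-e^{-2u}=0,\qquad L=\Delta+2e^{2u}+2e^{-2u}.
\end{equation}
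Away from $O$, the function $u$ extends smoothly by even reflection across the sides.

Near $O$ we have $u=v-(1-\frac2n)\log|w|$, with $v$ smooth in $\zeta$ and even across $S_1$ and $S_2$. In polar coordinates $w=re^{\ii\beta}$ this gives $rv_r=O(|\zeta|)$ and $v_\beta=O(|\zeta|\sin\beta\cos\beta)$. Hence
\begin{equation}\label{nearO}
u_x=-\frac{x}{|w|^2}\Big(1-\frac2n+O(|\zeta|)\Big),\qquad
u_y=-\frac{y}{|w|^2}\Big(1-\frac2n+O(|\zeta|)\Big),
\end{equation}
with constants depending only on the $C^2$-norm of $v$.

Let $E_1,E_2$ be the unit vectors along $f_x,f_y$, and put $Y=\cos\theta\,N-\sin\theta\,f$. The structure equations read
\begin{equation}\label{frame}
\begin{aligned}
(E_1)_x&=-u_yE_2+e^uY+e^{-u}N,& (E_1)_y&=u_xE_2,\\
(E_2)_y&=-u_xE_1+e^uY-e^{-u}N,& (E_2)_x&=u_yE_1,\\
N_x&=-(\cos\theta\,e^u+e^{-u})E_1,& N_y&=-(\cos\theta\,e^u-e^{-u})E_2.
\end{aligned}
\end{equation}
The data $(a,b,u,\theta)$ determine $f$.

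The \emph{transpose} $\wh f(x,y)=\sigma f(y,x)$ is a symmetric surface with data $(b,a,\wh u,\pi-\theta)$, where $\wh u(x,y)=u(y,x)$. So each statement below has a transposed version, with the indices $1\leftrightarrow2$ and $3\leftrightarrow4$ exchanged.

We put
\[
A=\int_Re^{2u},\quad A^*=\int_Re^{-2u},\quad \ell_j=\int_{S_j}e^u,\quad \ell_j^*=\int_{S_j}e^{-u},
\]
\[
B_j=\ell_j^*+\ell_j,\qquad D_j=\ell_j^*-\ell_j .
\]
By definition and by Gauss--Bonnet,
\begin{equation}\label{GB}
\W(f)=8nA,\qquad A^*=A+\tfrac\pi2-\alpha .
\end{equation}
Thus $\W\leq8\pi$ means $A\leq\alpha$ and $A^*\leq\frac\pi2$.

\subsection{Analytic tools}
We use the following two results.

\begin{lemma}[Bandle \cite{Ba}, see also \cite{Su}]\label{bandle}
Let $U$ be a simply connected planar domain. Let $\rho>0$ be continuous, with $\Delta\log\rho+2\rho\geq0$ weakly and $\int_U\rho\leq2\pi$. Then $\int|\nabla\chi|^2>2\int\rho\chi^2$ for every Lipschitz function $\chi\neq0$ with compact support in $U$.
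\end{lemma}

This is usually stated for smooth $\rho$. The continuous case follows by passing to a smaller domain, mollifying $\log\rho$ and multiplying by a constant slightly larger than $1$.

\begin{lemma}[Brezis--Merle \cite{BM}, Li--Shafrir \cite{LS}]\label{BMLS}
Let $-\Delta v_i=e^{2v_i}+h_i$ on a planar domain, with $\sup|h_i|$ and $\int e^{2v_i}$ bounded. Then a subsequence either is locally uniformly bounded, or tends to $-\infty$ locally uniformly off a finite set. In the second case $e^{2v_i}$ converges to a possibly empty sum of point masses with weights in $4\pi\mathbb N$.
\end{lemma}

The term $h_i$ is removed by subtracting its Newtonian potential. We apply the lemma in charts on connected surfaces, where all charts fall into the same case.

Test functions on $R$ will be Lipschitz for a smooth metric on $M$. Since $e^{\pm2u}dx\,dy$ are bounded densities on $M$, the corner $O$ does not contribute to integrations by parts. We write $\chi^+=\max(\chi,0)$ and $\chi^-=\min(\chi,0)$, and set
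\[
\Q(\chi)=\int_R|\nabla\chi|^2-2(e^{2u}+e^{-2u})\chi^2 .
\]

\begin{lemma}\label{mixed}
Suppose that $k>0$ solves $Lk=0$ on $R\setminus(S_2\cup S_4)$, with $k_y=0$ on $S_1$ and $S_3$. If $\chi$ vanishes on $S_2\cup S_4$, then $\Q(\chi)\geq0$, with equality only if $\chi$ is a constant multiple of $k$.
\end{lemma}

\begin{proof}
If $\chi$ vanishes near $S_2\cup S_4$, then $\Q(\chi)=\int k^2|\nabla(\chi/k)|^2$. Apply this to $(\chi-\eps)^++(\chi+\eps)^-$ and use Fatou's lemma as $\eps\to0$.
\end{proof}

\section{The fundamental quadrilateral}\label{S3}

\subsection{The lengths of the sides}

\begin{lemma}\label{balance}
Every symmetric surface satisfies
\begin{align*}
\ell_1^2+\ell_2^2-2\ell_1\ell_2\cos\alpha+\ell_3^2+\ell_4^2&\leq(2A)^2,\\
\ell_1^{*2}+\ell_2^{*2}+2\ell_1^*\ell_2^*\cos\alpha+\ell_3^{*2}+\ell_4^{*2}&\leq(2A^*)^2.
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{frame},
\begin{equation}\label{div}
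(e^uE_1)_x+(e^uE_2)_y=2e^{2u}Y,\qquad (e^{-u}E_1)_x-(e^{-u}E_2)_y=2e^{-2u}N .
\end{equation}
Hence $\sum\ell_jm_j=2\int_Re^{2u}Y$ and $\sum(-1)^j\ell_j^*m_j=2\int_Re^{-2u}N$. Now take norms, using $|Y|=|N|=1$.
\end{proof}

\begin{lemma}\label{closing}
If $\ell_j\leq\pi$ and $\ell_j^*\leq\pi$, then $|D_j|<\frac\pi2<B_j$.
\end{lemma}

\begin{proof}
The unit tangent $T$ of $f(S_j)$ has orthogonal values at the two ends. Indeed, at $O$ it lies in the span of $m_1,m_2$, and at any other corner it is, up to sign, the normal of the adjacent mirror.

Along $S_j$, the frame $F=(T,N,f)$ of $m_j^\perp$ satisfies $F'=F(e^uZ_1+e^{-u}Z_2)$. The constant matrices $Z_1,Z_2$ generate unit speed rotations in the planes of $T,Y$ and of $T,N$. They do not commute, as $\sin\theta\neq0$. Take the initial frame as a basis, and let $F_0=\exp(Z_2\int e^{-u})$. The curve $C=FF_0^{-1}$ in $\mathrm{SO}(3)$ satisfies $C^{-1}C'=e^uF_0Z_1F_0^{-1}$. It has length $\ell_j$ and is not a geodesic, so it ends at a rotation by an angle less than $\ell_j$.

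Since $F_0$ turns the initial tangent through the angle $\ell_j^*$, we get $|\frac\pi2-\ell_j^*|<\ell_j$. Exchanging the roles of $Z_1$ and $Z_2$ gives $|\frac\pi2-\ell_j|<\ell_j^*$.
\end{proof}

\begin{lemma}\label{trig}
Every symmetric surface satisfies the following identities and their transposes:
\begin{align}
\sin B_3\sin D_4&=\cos\alpha,\label{t1}\\
\sin B_3\cos D_4&=\sin\alpha\sin B_1,\label{t2}\\
\cos B_3\sin D_4&=\sin\alpha\sin D_2.\label{t3}
\end{align}
\end{lemma}

\begin{proof}
By Bonnet's theorem, there is an immersion of $R$ into $\R^3$ with metric $e^{2u}|dw|^2$ and principal curvatures $1\pm e^{-2u}$. This is the Euclidean cousin of $f$. Its frame $(\wt E_1,\wt E_2,\wt N)$ solves \eqref{frame} with $\theta=0$. Let $(e_1,e_2,e_3)$ be its value at $P$.

The conormal is constant along each side. Put $\vartheta=\int_x^a(e^u+e^{-u})$ on the horizontal sides and $\vartheta=\int_y^b(e^u-e^{-u})$ on the vertical ones. Integrating \eqref{frame}, we find the following tangent vectors and normals:
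\begin{equation}\label{sides}
\begin{aligned}
S_3:&\quad \wt E_1=\cos\vartheta\,e_1-\sin\vartheta\,e_3,& \wt N&=\sin\vartheta\,e_1+\cos\vartheta\,e_3,\\
S_4:&\quad \wt E_2=\cos\vartheta\,e_2-\sin\vartheta\,e_3,& \wt N&=\sin\vartheta\,e_2+\cos\vartheta\,e_3,\\
S_1:&\quad \wt E_1=\cos\vartheta\,e_1-\sin\vartheta\,N_1,& \wt N&=\sin\vartheta\,e_1+\cos\vartheta\,N_1,\\
S_2:&\quad \wt E_2=\cos\vartheta\,e_2-\sin\vartheta\,N_2,& \wt N&=\sin\vartheta\,e_2+\cos\vartheta\,N_2.
\end{aligned}
\end{equation}
Here $N_1=-\sin D_4\,e_2+\cos D_4\,e_3$ and $N_2=\sin B_3\,e_1+\cos B_3\,e_3$. The inner conormals of $S_1$ and $S_2$ are
\[
V_1=\cos D_4\,e_2+\sin D_4\,e_3,\qquad V_2=\cos B_3\,e_1-\sin B_3\,e_3 .
\]
At $O$, the tangents $T_1,T_2$ of $S_1,S_2$ are given by \eqref{sides} with $\vartheta=B_1$ and $\vartheta=-D_2$. They form the angle $\alpha$, so
\[
\ip{V_1}{V_2}=-\cos\alpha,\quad V_2=\sin\alpha\,T_1-\cos\alpha\,V_1,\quad V_1=\sin\alpha\,T_2-\cos\alpha\,V_2 .
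\]
The first equation is \eqref{t1}. Pairing the second with $N_1$ and the third with $N_2$ gives \eqref{t2} and \eqref{t3}.
\end{proof}

\subsection{Admissible surfaces}

\begin{definition}
A symmetric surface is \emph{admissible} if $u_x\leq0$ and $u_y\leq0$ on $R\setminus\{O\}$, and $B_j<\pi$ for all $j$.
\end{definition}

For an admissible surface, Lemma \ref{closing} and \eqref{t1} give
\begin{equation}\label{ranges}
0<D_j<\tfrac\pi2<B_j\leq\tfrac\pi2+\alpha,\qquad \ell_j<\tfrac\pi2\qquad(j=3,4).
\end{equation}
The function $u_x$ solves $Lu_x=0$. It vanishes on $S_2$ and $S_4$, and it is even across $S_1$ and $S_3$. By \eqref{nearO} and the strong maximum principle, $u_x<0$ for $0<x<a$. So Lemma \ref{mixed} applies with $k=-u_x$, and its transpose with $k=-u_y$.

\begin{lemma}\label{openclosed}
Among symmetric surfaces, admissibility is open and closed under smooth convergence.
\end{lemma}

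\begin{proof}
By Hopf's lemma, applied after reflection, $u_{xx}\neq0$ on $S_2\setminus\{O\}$ and on $S_4$. So $u_x\leq0$ is an open condition outside any neighborhood of $O$. Near $O$ it holds by \eqref{nearO}. The same applies to $u_y$, which proves openness.

A limit of admissible surfaces has monotone $u$ and $B_j\leq\pi$. As $\cos\alpha\neq0$, \eqref{t1} gives $B_3<\pi$. Then Lemma \ref{closing} and \eqref{t2} give $B_1<\pi$. Transposing gives the claim for $B_4$ and $B_2$.
\end{proof}

\subsection{Surfaces with energy at most $8\pi$}

\begin{proposition}\label{small}
A symmetric surface with $\W\leq8\pi$ is admissible.
\end{proposition}

\begin{proof}
We have $A\leq\alpha$ and $A^*\leq\frac\pi2$. Lemma \ref{balance} gives $\ell_j^*<\pi$ and $\ell_j\leq2\alpha/\sin\alpha<\pi$. So Lemma \ref{closing} shows that $|D_j|<\frac\pi2<B_j<2\pi$ for all $j$.

\smallskip
\emph{Step 1: $B_j<\pi$.}
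Suppose that $B_3\geq\pi$. By \eqref{t1}, $B_3=\pi+\beta$ and $D_4=-\delta$ with $\beta,\delta>0$, and
\[
\sin^2\tfrac{\beta+\delta}2\geq\sin\beta\sin\delta=\cos\alpha\geq\tfrac12 .
\]
Hence $\beta+\delta\geq\frac\pi2$.

Moreover $B_4-D_3\geq\alpha$. This is clear if $B_4>\frac{3\pi}2$. Otherwise $\cos B_4\leq0$, and the transpose of \eqref{t1} gives $\cos(B_4-D_3)\leq\cos\alpha$. Therefore
\[
2(\ell_3+\ell_4)=\pi+\beta+\delta+B_4-D_3\geq\tfrac{3\pi}2+\alpha .
\]
By \eqref{t2} we have $B_1>\pi$, so $\ell_1=\frac12(B_1-D_1)>\frac\pi4$. Lemma \ref{balance} now yields
\[
4\alpha^2\geq\tfrac12\big(\tfrac{3\pi}4+\tfrac\alpha2\big)^2+\tfrac{\pi^2}{16}\sin^2\alpha .
\]
For $n=3$ this says $\frac{256}{576}\geq\frac{269}{576}$. For $n\geq4$ it implies $\frac14\geq\frac9{32}$. Both are false.

So $B_3<\pi$, and \eqref{t2} gives $B_1<\pi$. By transposition $B_4,B_2<\pi$. In particular \eqref{ranges} holds.

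\smallskip
\emph{Step 2: $\ell_2^*\leq\ell_2\leq\frac\pi2$.}
The first inequality follows from \eqref{t3} and \eqref{ranges}. For the second, let $\check f\colon R\to\Sp^3$ be the minimal immersion with metric $e^{2u}|dw|^2$ and second fundamental form $2\,dx\,dy$. It maps the sides to arcs of great circles.

The function $h=\ip{\check f}{\check f(O)}$ solves $\Delta h+2e^{2u}h=0$, with Neumann conditions on $S_1$ and $S_2$. It equals $\cos\ell_2\cos s$ on $S_3$ and $\cos\ell_1\cos s$ on $S_4$. Here $s<\frac\pi2$ is the arc length measured towards $P$.

If $\ell_2>\frac\pi2$, then $h(P)<0$, so $h<0$ on $S_3\cup S_4$. Then $h^+\neq0$ extends evenly to a compactly supported function on the disk formed by the $2n$ copies of $R$ around $O$. It satisfies $\int|\nabla h^+|^2=2\int e^{2u}(h^+)^2$. The metric $e^{2u}|dw|^2$ on this disk has curvature at most $1$ and area $2nA\leq2\pi$. This contradicts Lemma \ref{bandle}.

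\smallskip
\emph{Step 3: monotonicity.}
For the Euclidean cousin, $k=\ip{\wt N}{e_1}$ solves $Lk=0$, and $k_y=0$ on $S_1$ and $S_3$. We read off its boundary values from \eqref{sides}:
\begin{itemize}
\item on $S_4$, $k=0$;
\item on $S_1$ and $S_3$, $k=\sin\vartheta$ with $0\leq\vartheta<\pi$;
\item on $S_2$, $k=\sin B_3\cos\vartheta$ with $|\vartheta|\leq\frac\pi2$, by Step 2.
\end{itemize}
So $k^-$ vanishes on $\partial R$, and $\Q(k^-)=0$.

By \eqref{gauss}, the function $\rho=e^{2u}+e^{-2u}$ satisfies $\Delta\log\rho+2\rho\geq0$. Also $\int_R\rho\leq\alpha+\frac\pi2<\pi$. Lemma \ref{bandle}, applied to $2\rho$, gives $\int|\nabla k^-|^2\geq4\int\rho(k^-)^2$. Hence $k^-=0$, and $k>0$ for $0<x<a$ by the strong maximum principle.

The function $(u_x)^+$ vanishes on $S_2\cup S_4$ and, by \eqref{nearO}, near $O$. It satisfies $\Q((u_x)^+)=0$, so it is zero by Lemma \ref{mixed}. By transposition, also $u_y\leq0$.
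\end{proof}

\section{Deforming the conformal type}\label{S4}

\subsection{First order derivatives}
Consider a normal variation $\psi N$ of a symmetric surface, where $\psi$ is $G$-invariant. Then
\begin{equation}\label{var}
2\sin^2\theta\,\dot H=e^{-2u}L\psi,\qquad
\dot t=-\frac2{ab\sin\theta}\int_R\psi e^{-2u},\qquad
\dot\W=16nH\int_R\psi e^{-2u}.
\end{equation}
The first and third formulas are the usual variations of $H$ and $\W$.

For the second, note that $e^{-t}$ is the least Dirichlet energy of a function on $R$ which equals $0$ on $S_2$ and $1$ on $S_4$. The minimizer is $x/a$, and its energy changes at the rate $a^{-2}\int_R\psi(k_1-k_2)$. By the Lax--Milgram lemma, this description also shows that $t$ depends analytically on the metric.

Along any family of symmetric surfaces, \eqref{GB} and \eqref{var} give
\begin{equation}\label{dA}
\dot A=-ab\cos\theta\;\dot t .
\end{equation}
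This makes explicit the Lagrange multiplier used in \cite{CHHT}.

\subsection{Nondegeneracy}

\begin{proposition}\label{nondeg}
Let $f$ be admissible. If $\psi$ is smooth and $G$-invariant, $\dot H$ is constant and $\dot t=0$, then $\psi=0$.
\end{proposition}

\begin{proof}
Put $\omega=\psi-\sin^2\theta\,\dot H$. The hypotheses read
\[
\Delta\psi+2e^{2u}\omega+2e^{-2u}\psi=0,\qquad \int_R\psi e^{-2u}=0 .
\]

\emph{Step 1: the recursion.}
The smooth Beltrami differential $\psi\bar q/(e^{2u}|dw|^2)$ on $M$ is orthogonal to $q$. Averaging over $G$ shows that it is orthogonal to all holomorphic quadratic differentials. So there is a smooth vector field $X\partial_w$ on $M$ with
\[
X_{\bar w}=e^{-2u}\psi .
\]
It is unique, so the corresponding real field is $G$-invariant. Hence $X$ is real on the horizontal sides and imaginary on the vertical ones.

The same holds for $Z=-2\psi_w-X$. Moreover $Z\,dw$ is a smooth form on $M$, and $Z_{\bar w}=e^{2u}\omega$. Define
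\[
\Omega=e^{-2u}(e^{2u}X)_w,\qquad \Psi=e^{2u}(e^{-2u}Z)_w .
\]
The function $\Omega$ and the quadratic differential $\Psi q$ are covariant derivatives of $X\partial_w$ and $Z\,dw$. So they are smooth on $M$. Using $4u_{w\bar w}=e^{-2u}-e^{2u}$, we compute
\begin{equation}\label{rec}
\Omega_{\bar w}=\Psi_{\bar w}=-\tfrac12\big(e^{2u}X+e^{-2u}Z\big).
\end{equation}
Thus $(\Omega-\Psi)q$ is an invariant holomorphic quadratic differential, and $\Omega-\Psi$ is a real constant.

Differentiating \eqref{rec} gives $\Delta\Omega+2e^{2u}\Omega+2e^{-2u}\Psi=0$, so $L(\Im\Omega)=0$. The function $\Im\Omega$ is odd under the reflections and therefore vanishes on $\partial R$. By Lemma \ref{mixed} it is a multiple of $u_x$. As it vanishes on $S_3$, it is zero. So $\Omega$ and $\Psi$ are real.

For $\eps=\pm1$ put
\[
X_\eps=X+\eps e^{-2u}\bar Z,\qquad \psi_\eps=\psi+\eps\Psi,\qquad c_\eps=\omega+\eps\Omega-\psi_\eps .
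\]
Then $c_\eps$ is a real constant. The definitions and the conjugate of \eqref{rec} give
\begin{equation}\label{system}
\begin{gathered}
(X_\eps)_{\bar w}=e^{-2u}\psi_\eps,\qquad (X_\eps)_w+2u_wX_\eps=\eps(\psi_\eps+c_\eps),\\
2(\psi_\eps)_w=-X_\eps-\eps e^{2u}\bar X_\eps .
\end{gathered}
\end{equation}

\emph{Step 2: integration along $S_3$ and $S_4$.}
Put $p=\eps e^uX_\eps$ on $S_3$ and $p=-\ii\eps e^uX_\eps$ on $S_4$. This function is real and vanishes at both ends of each of the two sides.

Parametrize either side by its arc length $s\in[0,\ell]$ in the metric $e^{2u}|dw|^2$, ending at $P$. Then \eqref{system} becomes
\[
p'=\kappa\psi_\eps+c_\eps,\qquad \psi_\eps'=-\kappa p,
\]
where $\kappa=1+\eps e^{-2u}$ on $S_3$ and $\kappa=1-\eps e^{-2u}$ on $S_4$. With $\vartheta(s)=\int_0^s\kappa$ we have $(p\cos\vartheta-\psi_\eps\sin\vartheta)'=c_\eps\cos\vartheta$. Hence
\begin{equation}\label{side}
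\psi_\eps(P)\sin\vartheta(\ell)+c_\eps\int_0^\ell\cos\vartheta\,ds=0 .
\end{equation}
By admissibility, $e^{-2u}$ increases with $s$.

On one of the two sides, $\kappa=1+e^{-2u}$. There $\vartheta$ is convex and increasing, and $\vartheta(\ell)=B_j\in(0,\pi)$. So $0\leq\vartheta\leq B_js/\ell$, and
\[
\int_0^\ell\cos\vartheta\,ds\geq\frac{\ell\sin B_j}{B_j}>0 .
\]
On the other side, $\kappa=1-e^{-2u}$. There $\vartheta$ is concave and $\vartheta(\ell)=-D_j$. By \eqref{ranges}, $-\frac\pi2<-D_j\leq\vartheta\leq\ell<\frac\pi2$, so the integral is again positive.

Since $\sin\vartheta(\ell)$ has opposite signs on the two sides, the two equations \eqref{side} force $\psi_\eps(P)=c_\eps=0$. Now \eqref{system} expresses all first derivatives of $(X_\eps,\psi_\eps)$ linearly in $(X_\eps,\psi_\eps)$, and this pair vanishes at $P$. So it vanishes identically, and $2\psi=\psi_1+\psi_{-1}=0$.
\end{proof}

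\begin{corollary}\label{local}
The symmetric surfaces near an admissible one form a real analytic curve parametrized by $t$.
\end{corollary}

\begin{proof}
Write nearby equivariant immersions as normal graphs of invariant functions $\psi\in C^{2,1/2}(M)$. The map $(\psi,H)\mapsto(H(\psi)-H,\,t(\psi))$ is analytic, with values in the product of the invariant $C^{0,1/2}$-functions and $\R$. Its differential is Fredholm of index zero, and it is injective by Proposition \ref{nondeg}. Apply the inverse function theorem.
\end{proof}

\subsection{Compactness}
For an admissible surface, monotonicity gives
\begin{equation}\label{pointwise}
e^u\leq\frac{\pi}{\max(x,y)},\qquad e^{-u}\leq\frac\pi{a-x}.
\end{equation}
It also gives $e^{-2u(x,y)}\leq e^{-u(x,b)}e^{-u(a,y)}$. With \eqref{GB} and the Cauchy--Schwarz inequality, this yields
\begin{equation}\label{mass}
A<A^*\leq\ell_3^*\ell_4^*<\pi^2,\qquad ab<\pi^2 .
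\end{equation}
The curve $f(S_3\cup S_4)$ meets all four mirrors, which have no common point. So there is a constant $c_0=c_0(n)>0$ with
\begin{equation}\label{lower}
(\ell_3+\ell_4)\sin\theta\geq c_0 .
\end{equation}
In particular $H$ is uniformly bounded.

\begin{lemma}\label{neck}
There is $C=C(n)$ such that $be^{-u}\leq C$ on every admissible surface with $a\geq b$.
\end{lemma}

\begin{proof}
The maximum of $be^{-u}$ is $\Lambda=be^{-u(P)}$. Suppose that $\Lambda\to\infty$ along a sequence. Extend $u$ by reflection and put
\[
V(z)=u(P)-u(P+e^{u(P)}z),\qquad |z|<\Lambda/2 .
\]
Then $V\leq V(0)=0$, and $-\Delta V=e^{2V}+O(\Lambda^{-2})$ by \eqref{pointwise}.

By Harnack's inequality and \eqref{mass}, a subsequence converges to an entire solution of $-\Delta V=e^{2V}$ with $\int e^{2V}<\infty$. By Chen--Li \cite{CL}, this solution is $e^V=(1+|z|^2/4)^{-1}$. Its integral along a ray from $0$ is $\pi$. Hence $\liminf\ell_3^*\geq\pi$, contradicting \eqref{ranges}.
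\end{proof}

\begin{proposition}\label{global}
Every admissible surface lies on a unique real analytic family $(f_t)_{t\in\R}$ of admissible surfaces parametrized by $t$.
\end{proposition}

\begin{proof}
In view of Lemma \ref{openclosed} and Corollary \ref{local}, it suffices to show that a sequence of admissible surfaces with convergent $t$ has a smoothly convergent subsequence. By transposition we may assume $t\geq0$.

The conformal structures and the differentials $b^{-2}q$ converge. In converging holomorphic charts $z$, write
\[
e^{2u}|dw|^2=e^{2v}|dz|^2,\qquad e^{-2u}|dw|^2=h|dz|^2 .
\]
Then $-\Delta v=e^{2v}-h$, and $h$ is locally uniformly bounded by Lemma \ref{neck}. By \eqref{mass}, Lemma \ref{BMLS} applies.

In its second case, $be^u\to0$ off a finite set. Monotonicity gives $\ell_3\leq ae^{u(0,y)}$ and $\ell_4\leq be^{u(x,0)}$ for all $x,y$. So $\ell_3+\ell_4\to0$, which contradicts \eqref{lower}.

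Hence $v$ is bounded. As $h=|q/dz^2|^2e^{-2v}$ and $b$ is bounded, elliptic regularity bounds all derivatives of $v$. Since $H$ is bounded too, a subsequence of the immersions converges smoothly to a symmetric surface.
\end{proof}

\section{Degenerating conformal type}\label{S5}

In this section $(f_t)$ is a family as in Proposition \ref{global}. We use the coordinate $w/b$, still written $x+\ii y$, so that $R=[0,T]\times[0,1]$ with $T=e^t$. Put $\rho_\pm=b^2e^{\pm2u}$. Then
\begin{equation}\label{scaled}
\Delta u=\rho_--\rho_+,\qquad \rho_+\leq\frac{\pi^2}{x^2},\qquad \rho_-\leq\frac{\pi^2}{(T-x)^2},\qquad b^2\leq\frac{\pi^2}T .
\end{equation}

\begin{proposition}\label{limit}
As $t\to\infty$, we have $A\to\alpha$ and $H\to0$. The surfaces converge to $\Pi_4$ with multiplicity two, smoothly away from $n$ equally spaced points of $\Pi_3\cap\Pi_4$. Moreover, $\rho_+$ is bounded below on $[0,1]^2$ by a positive constant independent of large $t$.
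\end{proposition}

\begin{proof}
\emph{The energy.} Put $J=-\int_0^1u_x(T/2,y)\,dy$. By \eqref{scaled},
\[
J=\int_{\{x>T/2\}}\Delta u=A^*+O(1/T).
\]
Along the segment $x=T/2$, equations \eqref{frame} read
\[
(E_1)_y=u_xE_2,\qquad (E_2)_y=-u_xE_1+O(1/T).
\]
So the values of $E_2$ at its two ends have inner product $\cos J+O(1/T)$. These values are $-m_1$ and $m_3$. Hence $\cos A^*\to0$.

By \eqref{ranges} we have $\ell_3^*\leq\frac{5\pi}6$ and $\ell_4^*<\frac\pi2+\ell_4\leq\frac\pi2+\frac\pi T$. So \eqref{mass} gives
\[
\limsup A^*\leq\tfrac{5\pi^2}{12}<\tfrac{3\pi}2 .
\]
Therefore $A^*\to\frac\pi2$, and $A\to\alpha$ by \eqref{GB}.

\smallskip
\emph{The two sheets.} Let $G'=\langle r_1,r_2,r_3\rangle$, a group of order $4n$. The surface $M$ is the union of $G'R$ and its image under $r_4$. The interiors of the sets $G'R$ exhaust a surface $M_\infty$ glued from $4n$ half strips. Conformally, $M_\infty$ is a sphere with $n$ punctures.

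Consider any sequence $t\to\infty$, and apply Lemma \ref{BMLS} on $M_\infty$ to the metrics $\rho_+(dx^2+dy^2)$. By \eqref{scaled} no area escapes into the punctures. So any limit measure has mass $4n\alpha=4\pi$. It is invariant under $G'$, which has no common fixed point in $M_\infty$. This excludes the second case of the lemma.

Hence a subsequence of the $f_t$ converges smoothly on compact sets to a conformal immersion $f_\infty$ of $M_\infty$. By monotonicity, this also gives the lower bound for $\rho_+$.

As $b\to0$, the limit is totally umbilic, so its image lies in a round sphere $S$. Since $\W(f_\infty)=4\pi$, it has the same area as $S$. Thus it extends over the punctures to a conformal diffeomorphism onto $S$. The sphere $S$ meets $\Pi_1,\Pi_2,\Pi_3$ orthogonally, so its centers are $\pm m_4$.

\smallskip
\emph{The necks.} Integrate the first equation of \eqref{div} over $\{x\geq s\}$. By \eqref{scaled}, the integral of the right hand side and the flux through $x=s$ are $O(1/s)$, uniformly in $t$. The other three sides have the orthonormal conormals $m_1,m_3,m_4$, so their lengths are $O(1/s)$. Each vertical segment in $\{x\geq s\}$ also has length $O(1/s)$.

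Therefore $f_t(\{x\geq s\})$ has diameter $O(1/s)$. It meets $\Pi_1$, $\Pi_3$ and $\Pi_4$, so $S$ contains one of the two points of $\Pi_1\cap\Pi_3\cap\Pi_4$. It follows that $S=\Pi_4$ and $H\to0$.

The point in question is the limit of $f_t(P)$. By continuity in $t$, it does not depend on the subsequence. Its $G$-orbit consists of the $n$ points in the statement.
\end{proof}

\section{Mean curvature and Willmore energy}\label{S6}

\subsection{Reflection in the diagonal}

\begin{lemma}\label{diag}
An admissible surface with $a\geq b$ satisfies $u\geq\wh u$ on the triangle $\{0<x<y<b\}$. If $a=b$, then $u=\wh u$.
\end{lemma}

\begin{proof}
We consider the family $(f_t)$ through the surface, in the notation of Section \ref{S5}, for $t>0$. On $\mathcal T=\{0<x<y<1\}$ the function $d=u-\wh u$ is smooth, also in the coordinate $\zeta$ at $O$. It solves
\[
\Delta d+Vd=0,\qquad V=4b^2\int_0^1\cosh(2\wh u+2sd)\,ds .
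\]
It vanishes on the diagonal, and $d_x=0$ on $x=0$. On $y=1$ we have $d_y=-u_x(1,x)>0$. So every $\chi$ vanishing on the diagonal satisfies
\begin{equation}\label{green}
\int_{\mathcal T}\ip{\nabla d}{\nabla\chi}-Vd\chi=\int_{\{y=1\}}\chi\,d_y .
\end{equation}

Let $\lambda(t)$ be the infimum of $\int_{\mathcal T}|\nabla\chi|^2/\int_{\mathcal T}V\chi^2$ over such $\chi$. It is continuous in $t$. If $\lambda(t)=1$, inserting a positive first eigenfunction in \eqref{green} gives zero on the left and a positive number on the right. So $\lambda(t)\neq1$ for all $t>0$.

We claim that $\lambda(t)>1$ for large $t$. Let $\rho=\max(\rho_+,\wh\rho_+)$ on $\mathcal T$, where $\wh\rho_+(x,y)=\rho_+(y,x)$. By \eqref{scaled} and Proposition \ref{limit}, $V\leq(2+o(1))\rho$.

Reflect $\mathcal T$ in $x=0$ and $y=1$ to obtain a square, and extend all functions evenly. Both $\rho_+$ and $\wh\rho_+$ satisfy the differential inequality of Lemma \ref{bandle} on this square. Indeed, the only kink is that of $\wh u$ along $y=1$, and it is convex because $u_x\leq0$. So their maximum $\rho$ satisfies the inequality as well.

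The integral of $\rho$ over the square is at most $4A\leq\frac{4\pi}3+o(1)$. Lemma \ref{bandle}, applied to $\frac54\rho$, gives $\lambda(t)\geq\frac54-o(1)$. This proves the claim.

Hence $\lambda(t)>1$ for all $t>0$. Taking $\chi=d^-$ in \eqref{green} gives $d^-=0$. By continuity, $d\geq0$ also for $t=0$. The transposed family gives the opposite inequality at $t=0$.
\end{proof}

\subsection{Minimal surfaces in the family}
For $j=3,4$, let $\lambda_j$ be the infimum of $\int_R|\nabla\chi|^2/\int_Re^{2u}\chi^2$ over the functions $\chi$ vanishing on $S_j$.

\begin{lemma}\label{eigen}
If $f$ is admissible and $H=0$, then $\lambda_3=\lambda_4=2$.
\end{lemma}

\begin{proof}
By transposition it suffices to treat $\lambda_3$. For $m=\pm m_3$, the function $h=\ip fm\not\equiv0$ solves $\Delta h+2e^{2u}h=0$. It vanishes on $S_3$ and has Neumann conditions on the other sides. We have to show that it does not change sign.

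We first consider $S_1$. There we write $e^u=\mu\sin\beta$ and $e^{-u}=\mu\cos\beta$, with $\mu>0$. The angle $\beta$ decreases from $\frac\pi2$ at $O$ to a value $\beta_1>0$ at $w=a$. The parameter $\tau=\int\mu\,dx$ runs through an interval of length less than $B_1<\pi$. Let
\[
c=\cos\beta\,f+\sin\beta\,N
\]
be the evolute of $f(S_1)$. From \eqref{frame} with $\theta=\frac\pi2$ we get
\[
c_\tau=\beta_\tau(\cos\beta\,N-\sin\beta\,f),\qquad (E_1)_{\tau\tau}+E_1=-\beta_\tau c .
\]
So $c$ is a curve in $\Pi_1$ of length $\frac\pi2-\beta_1$.

Let $e$ be the initial value of $E_1$ on $S_1$. Its final value is $m_4$, and $(e,m_4,m_3)$ is an orthonormal basis of $m_1^\perp$. The curve $c$ starts at a point $c_0\perp e$ and ends at a point $c_1\perp m_4$. For any point of $\Pi_1\cap\Pi_3$, the distances to the great circles $e^\perp$ and $m_4^\perp$ of $\Pi_1$ add up to $\frac\pi2$. So $c$ does not meet $\Pi_3$, and we choose the sign of $m$ such that $\ip cm>0$.

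The function $r=\ip{E_1}m$ vanishes at both ends of $S_1$ and satisfies $r_{\tau\tau}+r\geq0$. As the interval is shorter than $\pi$, we get $r\leq0$. So $h$ is nonincreasing along $S_1$.

Furthermore $\ip{c_0}{c_1}=\ip{c_0}m\ip{c_1}m\leq\ip{c_1}m$. This gives
\[
\dist(f(a),m)\leq\beta_1+\dist(c_1,m)\leq\beta_1+\dist(c_0,c_1)\leq\tfrac\pi2 .
\]
Hence $h\geq0$ on $S_1$.

Now $h^-$ vanishes on $S_1\cup S_3$, and $\Q(h^-)=-2\int_Re^{-2u}(h^-)^2$. The transpose of Lemma \ref{mixed} gives $h^-=0$.
\end{proof}

\begin{proposition}\label{H}
An admissible surface with $a\neq b$ is not minimal.
\end{proposition}

\begin{proof}
Suppose that $H=0$ and, after transposing, that $a>b$. Let $h\geq0$ be the first eigenfunction for $\lambda_3=2$.

Rearrange $h$ decreasingly on each horizontal segment. This does not increase the Dirichlet integral \cite{Ka}. It does not decrease $\int e^{2u}h^2$, because $u_x\leq0$. Since the first eigenvalue is simple, $h$ equals its rearrangement, so $h_x\leq0$. Therefore
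\[
\int_{[0,b]^2}|\nabla h|^2-2e^{2u}h^2=\int_0^b(hh_x)(b,y)\,dy\leq0 .
\]

We now polarize $h$ in the diagonal. On the square $[0,b]^2$ put $\wh h(x,y)=h(y,x)$ and
\[
\chi=\max(h,\wh h)\quad\text{for }x\leq y,\qquad \chi=\min(h,\wh h)\quad\text{for }x\geq y .
\]
On the square, $\chi$ has the same Dirichlet integral as $h$, and $\int e^{2u}\chi^2\geq\int e^{2u}h^2$ by Lemma \ref{diag}. It vanishes on $x=b$, so we can extend it by zero to $R$.

The extension vanishes on $S_4$ and has Rayleigh quotient at most $2=\lambda_4$. So it is a first eigenfunction which vanishes on an open set. This is impossible.
\end{proof}

\subsection{Proof of Theorems \ref{T1} and \ref{T2}}
Let $f$ be any symmetric surface with $\W\leq8\pi$. By Propositions \ref{small} and \ref{global}, it lies on a family $(f_t)_{t\in\R}$ of admissible surfaces.

Proposition \ref{limit} and its transpose give $A(t)\to\alpha$ as $t\to\pm\infty$. By \eqref{dA} and Proposition \ref{H}, $A'(t)\neq0$ for $t\neq0$. Rolle's theorem gives $A'(0)=0$, so $f_0$ is minimal.

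It also follows that $A-\alpha$ has no zero. Since $A\leq\alpha$ at $f$, we have $A<\alpha$ everywhere, and $A$ increases strictly with $|t|$. Thus $\W(f_t)<8\pi$, and all $f_t$ are embeddings by the Li--Yau inequality \cite{LY}.

By Lemma \ref{diag}, $f_0$ has the same data as its transpose. So its image is invariant under $\langle G,\sigma\rangle$. Kapouleas and Wiygul \cite{KW2} proved that a closed embedded minimal surface of genus $g$ with the symmetries of $\xi_{1,g}$ is congruent to $\xi_{1,g}$. So $f_0$ parametrizes a Lawson surface.

The square $R$ is one of the $8n$ congruent pieces cut out by the curvature lines through the umbilics, and $u=\wh u$. Hence the data of $f_0$ are determined by $\xi_{1,g}$. Consequently the family $(f_t)$ does not depend on $f$. In particular it coincides with its transpose, that is, $f_{-t}=\wh{f_t}$.

Such a surface $f$ exists, since $\Area(\xi_{1,g})<8\pi$ by Kusner \cite{Ku} and $\xi_{1,g}$ is a symmetric surface by Lemma \ref{topology}. Put $f_{g,\varphi}=f_{t(\varphi)}$. Together with Proposition \ref{limit}, the above proves Theorem \ref{T1}.

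By Lemma \ref{topology}, any surface as in Theorem \ref{T2} is congruent to a symmetric one. So it belongs to the family. The parameter $\varphi\in(0,\frac\pi4]$ is determined by its energy. \qed

\section{The area of the Lawson surfaces $\xi_{k,l}$}\label{S7}

\begin{proof}[Proof of Theorem \ref{T3}]
In $\Sp^3\subset\C^2$ consider the tetrahedron
\[
\mathcal T_{k,l}=\big\{0\leq\arg z_1\leq\tfrac\pi{k+1},\ 0\leq\arg z_2\leq\tfrac\pi{l+1}\big\}.
\]
Let $\Gamma_{k,l}$ be the geodesic quadrilateral with consecutive vertices $(1,0)$, $(0,1)$, $(e^{\ii\pi/(k+1)},0)$ and $(0,e^{\ii\pi/(l+1)})$. The surface $\xi_{k,l}$ consists of $2(k+1)(l+1)$ copies of a disk $\mathcal D_{k,l}\subset\mathcal T_{k,l}$ which has least area among the disks spanning $\Gamma_{k,l}$, see \cite{L} and \cite[Theorem 3.1]{KW2}.

Let $k'>k$ and $c=\frac{k'+1}{k+1}$. The Lipschitz map
\[
\mathcal T_{k',l}\to\mathcal T_{k,l},\qquad (re^{\ii\beta},z_2)\mapsto(re^{\ii c\beta},z_2)
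\]
sends $\Gamma_{k',l}$ to $\Gamma_{k,l}$. Its differential stretches the direction $\partial_\beta$ by $c$ and is isometric on the orthogonal complement. So it multiplies area elements by at most $c$, with equality only for planes containing $\partial_\beta$.

At the vertex $(1,0)$ the tangent plane of $\mathcal D_{k',l}$ is $\{0\}\times\C$, which is orthogonal to $\partial_\beta$. The inequality is therefore strict near this vertex, and
\[
\Area(\mathcal D_{k,l})<c\,\Area(\mathcal D_{k',l}).
\]
Multiplying by $2(k+1)(l+1)$ gives $\Area(\xi_{k,l})<\Area(\xi_{k',l})$. The argument for $l$ is the same.
\end{proof}

\appendix
\section{Topology of the fundamental piece}

\begin{lemma}\label{topology}
Let $\Sigma\subset\Sp^3$ be a closed connected embedded surface of genus $g\geq2$ which is invariant under $G$. After possibly applying the isometry which exchanges $m_3$ and $m_4$ and fixes $m_1$ and $m_2$, it is the image of an equivariant embedding of $M$.
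\end{lemma}

\begin{proof}
The surface meets the mirrors orthogonally. Otherwise some $r_j$ would restrict to an isometry of $\Sigma$ with a fixed point and identity differential there, which gives $\Sigma=\Pi_j$.

So $\Sigma$ avoids the vertices of a fundamental tetrahedron of $G$, and intersects the tetrahedron in a connected surface with corners $K\cong\Sigma/G$. As $\Sigma$ is connected and no three of the $r_j$ generate $G$, the piece $K$ meets all four faces.

Let $K$ have $i$ corners of angle $\frac\pi2$ and $k$ corners of angle $\alpha$. Dividing the Euler characteristic $4-2n$ of $\Sigma$ by $8n$ gives
\[
\chi(K)-\frac i4-\frac{k(n-1)}{2n}=\frac1{2n}-\frac14\in\big(-\tfrac14,0\big).
\]
If $\chi(K)\leq0$, the left hand side is $0$ or at most $-\frac14$. So $K$ is a disk, and $i-3=(1-k)(2-\frac2n)$.

The boundary of $K$ passes through all four faces, and all corners on $\Pi_3$ and $\Pi_4$ are right angles. Hence $i\geq3$. As $2-\frac2n$ is not an integer, $k=1$ and $i=3$.

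Thus $K$ is a quadrilateral with one side on each face, and the sides on $\Pi_1$ and $\Pi_2$ are adjacent. After the exchange, if necessary, the sides lie on $\Pi_1,\Pi_2,\Pi_3,\Pi_4$ in cyclic order. A conformal map from a rectangle onto $K$ then extends by reflection to the required embedding.
\end{proof}

\end{document}
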